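# Compactifications of cluster varieties and special Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** By [GHKK18] and [CMN22], a broken line convex polytope $S$ in the tropicalization of the mirror compactifies a cluster variety $V$ to a log Calabi–Yau pair $(Y,D)$. When $V$ is a torus, $S$ is also the base of a Lagrangian torus fibration. We prove an asymptotic version of this for cluster varieties of every dimension, in the metric form predicted by Strominger, Yau and Zaslow. As the cone angles along $D$ tend to zero, the Kähler–Einstein metrics of $Y$ (twisted ones, if $S$ fails a barycenter condition) converge smoothly, over an open set of full measure, to a real Monge–Ampère metric on $V^{\rm trop}(\mathbb R)$. Almost all of the volume of $Y$ is fibered by special Lagrangian tori. A Legendre transform built from theta functions identifies the base, together with its action coordinates, with an open subset of $S$ of full measure.

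## 1 Introduction

Cluster varieties, which grew out of [FZ02] and [FG09], are unions of algebraic tori. They come in dual pairs $V,V^\vee$, and in good cases $\Gamma(V,\mathcal O_V)$ has a basis of theta functions $\vartheta_m$ indexed by the integral tropical points of $V^\vee$ [GHKK18]. A polytope $S\subset (V^\vee)^{\rm trop}(\mathbb R)$ is *positive* when the theta functions in its dilations span a graded ring. In that case it defines a compactification $Y$ of $V$ with anticanonical boundary $D$. Cheung, Magee and Nájera Chávez proved that positivity is equivalent to convexity along broken lines [CMN22]. The algebraic role of the polytope of a toric variety thus carries over to cluster varieties.

The polytope of a toric variety has a second role, as the base of the moment map. The Strominger–Yau–Zaslow conjecture [SYZ96], adapted to anticanonical pairs by Auroux [Aur07], predicts that this carries over too. The variety $Y\setminus D$ should be fibered by special Lagrangian tori. The base should be $V^{\rm trop}(\mathbb R)$ in its complex affine structure and $S$ in its symplectic one. This prediction is the geometric reason for regarding cluster duality as mirror symmetry. In general no torus of full dimension acts on $Y$, so the fibration has to come from a metric.

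We use Kähler–Einstein metrics with small cone angles along $D$. Fix a seed torus $T\subset V$ of dimension $n$, with character lattice $M$ and cocharacter lattice $N$. It identifies $V^{\rm trop}(\mathbb R)$ with $N_{\mathbb R}$ and $(V^\vee)^{\rm trop}(\mathbb R)$ with $M_{\mathbb R}$. The pairing
$$c(x,m)=\max\{\langle x,p\rangle : p\in \operatorname{Newt}\vartheta_m\}$$
extends to $N_{\mathbb R}\times M_{\mathbb R}$. Write $\operatorname{av}$ for the average over $S$, and put
$$h(x)=\max_{m\in S}c(x,m),\qquad b(x)=\operatorname{av}c(x,\cdot).$$
Let $N_0\subset N_{\mathbb R}$ be the annihilator of the exponents $p^*(e_i)$ of the exchange binomials. It is spanned by the one-parameter subgroups of $T$ that act on $V$.

**Definition 1.1.** The polytope $S$ is *balanced* if $b=0$ on $N_0$ and $b>0$ off $N_0$. A number $\tau\in(0,1]$ is *admissible* if either $\tau=1$ and $S$ is balanced, or $\tau<1$ and $\tau b+(1-\tau)h>0$ on $N_{\mathbb R}\setminus\{0\}$.

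For a torus, balanced means that the barycenter of $S$ is the origin. For any $S$ with the origin in its interior, all small $\tau$ are admissible. Let $L=\sum a_jD_j$ be the polarization defined by $S$, and let $\omega_0\in c_1(L)$ be the Fubini–Study form given by theta functions. We consider metrics $\omega_\beta\in\beta c_1(L)$ satisfying
$$\operatorname{Ric}\omega_\beta=\tau\,\omega_\beta+(1-\tau)\beta\,\omega_0+\sum_j(1-\beta a_j)[D_j].\tag{1.1}$$
For $\tau=1$ these are the Kähler–Einstein metrics with cone angles $2\pi\beta a_j$. For $\tau<1$ we always mean the solutions that minimize the Ding functional. An $n$-dimensional real submanifold of $T$ is *special Lagrangian* if $\omega_\beta$ and $\operatorname{Im}(i^{-n}\Omega)$ vanish on it, where $\Omega=\bigwedge d\log z_j$.

**Theorem 1.2.** *Let $V$ be a cluster $\mathcal A$-variety of full rank with a reddening sequence. Let $S$ be a rational broken line convex polytope with $0$ in its interior, and let $\tau$ be admissible. Then $\omega_\beta$ exists for all small rational $\beta>0$, and as $\beta\to0$:*

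1. *over an open set $B\subset V^{\rm trop}(\mathbb R)$ of full measure, $\omega_\beta$ collapses smoothly to the Hessian metric of a solution $u$ of*
$$\det D^2u=\operatorname{vol}(S)\,e^{-\tau u-(1-\tau)h};$$
2. *an open subset of $Y$ whose share of the volume tends to $1$ is fibered by special Lagrangian tori;*
3. *the Legendre transform of $u$ with respect to $c$ embeds $B$ as an open subset of $S$ of full measure, and the limiting action coordinates are piecewise unimodular linear coordinates on $S$.*

Theorem 6.1 is the precise statement. It applies with $\tau=1$ to every Grassmannian with its positroid divisor (Example 6.3). We make no claim about singular fibers or about the region of small volume that is left out.

The proof has two main parts. The first is a comparison of the Ding functional of $Y$ with a functional on convex functions, uniformly in $\beta$. It rests on a determinant estimate which uses that theta functions have integer coefficients. The second concerns the walls of the scattering diagram, which may be dense. We show that near almost every point of $V^{\rm trop}(\mathbb R)$, all theta functions relevant to the limit have a single dominant monomial on one common neighborhood.

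For toric varieties, Kähler–Einstein metrics reduce exactly to a real Monge–Ampère equation [WZ04, BB13], and Section 3.1 adapts the variational method of [BB13, CK15]. The small angle limit was proposed by Donaldson [Don12] and discussed for general log Calabi–Yau pairs by Odaka [Oda20]. It is understood for a smooth anticanonical divisor [BG22]. For surfaces, special Lagrangian fibrations on complements of anticanonical divisors were constructed in [CJL21].

The closest work concerns degenerating families of *compact* Calabi–Yau manifolds. There Y. Li proved the SYZ conjecture on a region of almost full volume, given a valuatively independent basis [Li25, Li26]; such bases were constructed by Blum and Liu [BL26]. We owe our strategy to Li. This includes the use of tropical theta functions as a transport cost, the use of Okounkov bodies, and the passage from potentials to tori through the results of Kołodziej, Savin and Zhang [Li22]. In our setting the variety is fixed, the base is not compact, the Ricci curvature is positive and stability enters. We work directly in a seed torus and do not use Li's theorems. The essential input from cluster theory is [CMMM25].

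### Structure of the paper

Section 2 collects background. Section 3 solves the tropical problem and studies Newton polytopes near its solution. In Section 4 we pass from plurisubharmonic functions to convex functions and construct the metrics. In Section 5 we prove smooth convergence and construct the tori. Section 6 contains the main theorem and examples.

## 2 Background

We fix Euclidean norms on $M_{\mathbb R}$ and $N_{\mathbb R}$ and normalize Lebesgue measure by the lattices. The letter $C$ denotes positive constants independent of $\beta$.

### 2.1 Cluster varieties and theta functions

Let $V$ be as in Theorem 1.2, with frozen variables inverted, and let $R=\Gamma(V,\mathcal O_V)\subset\mathbb C[M]$. Full rank means that the vectors $v_i=p^*(e_i)$, for $i$ unfrozen, are linearly independent. We use the following facts.

- **(T1)** The $\vartheta_m$, $m\in M$, form a basis of $R$, and $\vartheta_0=1$. Each $\vartheta_m-z^m$ is an integer combination of monomials $z^{m+v}$, with $v$ a nonempty sum of vectors $v_i$ [GHKK18, Theorem 0.3 and Proposition 0.14].
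- **(T2)** $\operatorname{Newt}(\sum a_m\vartheta_m)$ is the convex hull of the $\operatorname{Newt}\vartheta_m$ with $a_m\ne0$. This is valuative independence [CMMM25, Theorem 1.1(1)].
- **(T3)** For $x\in N$, the function $c(x,\cdot)$ is a maximum of finitely many integral linear functions. This follows from theta reciprocity [CMMM25, Theorem 1.1(2)].

By (T3), the polytope $\Pi(m)=\frac1k\operatorname{Newt}\vartheta_{km}$ is well defined for $m\in M_{\mathbb Q}$, and $c$ extends to a function that is convex and positively homogeneous in each variable. It satisfies
$$c(x,m)\ge\langle x,m\rangle,\qquad |c(x,m)-c(x,m')|\le C|x||m-m'|,\tag{2.1}$$
and $c(x+\xi,m)=c(x,m)+\langle\xi,m\rangle$ for $\xi\in N_0$. Fix $C_0$ such that $C_0^{-1}|x|\le h(x)\le C_0|x|$.

### 2.2 The compactification

Let $R_k$ be the span of the $\vartheta_m$ with $m\in kS$. By [CMN22], $\bigoplus R_k$ is a graded ring. By (T1) it degenerates to the semigroup ring of the cone over $S$, so it is finitely generated and normal. Let $Y$ be its $\operatorname{Proj}$, let $L$ be the ample $\mathbb Q$-divisor cut out by $1\in R_1$, and let $D$ be the support of $L$. Then $Y\setminus D=\operatorname{Spec}R$ contains $T$, and it is covered by seed tori up to codimension two.

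Fix $k_0$ such that $k_0S$ is a normal lattice polytope. Degrees $k$ are always multiples of $k_0$, so that $R_k=H^0(Y,kL)$. The next lemma is essentially in [GHKK18, Section 8.5].

**Lemma 2.1.** $\operatorname{div}\Omega=-D$.

*Proof.* The form $\Omega$ has no zeros or poles off $D$ and has at most simple poles, so $-\operatorname{div}\Omega\le D$.

Suppose that $m$ is interior to $kS$. Then $m\in k'S$ for some rational $k'<k$. The set $k'S$ is broken line convex, hence positive. So $\vartheta_m^l$ is a combination of theta functions indexed by $lk'S$, and $\vartheta_m$ vanishes on $D$ as a section of $kL$. Therefore $h^0(D,kL)\le\#(M\cap\partial(kS))$ for large $k$.

Comparing the second coefficients in the Ehrhart and Riemann–Roch expansions of $\dim R_k$ now gives $D\cdot L^{n-1}\le-\operatorname{div}\Omega\cdot L^{n-1}$. Since $L$ is ample, the lemma follows. ∎

### 2.3 Metrics and energy

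Put $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\operatorname{Log}z=(\log|z_j|^2)_j$. Let $\mu$ be the Haar measure of $T$ that $\operatorname{Log}$ pushes to Lebesgue measure. Set
$$\varphi_0=\frac1{k_0}\log\sum_{m\in k_0S\cap M}|\vartheta_m|^2,\qquad \omega_0=dd^c\varphi_0 .$$
Let $\mathcal P$ be the set of functions $\varphi$ on $T$ such that $\varphi-\varphi_0$ extends to an $\omega_0$-plurisubharmonic function on $Y$. Write $\operatorname{MA}(\varphi)=(dd^c\varphi)^n/L^n$. Let $E$ be the Monge–Ampère energy, the primitive of $\operatorname{MA}$ with $E(\varphi_0)=0$.

Fix an admissible $\tau$. For functions $\varphi$ on $T$ and $u$ on $N_{\mathbb R}$, write
$$\bar\varphi=\tau\varphi+(1-\tau)\varphi_0,\qquad \bar u=\tau u+(1-\tau)h .$$
By Lemma 2.1, equation (1.1) for $\omega_\beta=\beta\,dd^c\varphi$ becomes, after adjusting $\varphi$ by a constant,
$$\operatorname{MA}(\varphi)=\beta^ne^{-\beta\bar\varphi}\mu .\tag{2.2}$$
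Its Ding functional is
$$\mathcal D_\beta(\varphi)=-\beta E(\varphi)-\frac1\tau\log\Big(\beta^n\int e^{-\beta\bar\varphi}\mu\Big).$$
We use three results of pluripotential theory, applied on a resolution of $Y$ where necessary.

- **(P1)** For a non-pluripolar compact set $K$, we have $\sup_Y(\varphi-\varphi_0)\le\sup_K(\varphi-\varphi_0)+C$ for all $\varphi\in\mathcal P$ [GZ17].
- **(P2)** Suppose that $\beta L\le D$ and $\int e^{-\beta\varphi_0}\mu<\infty$, so that $(Y,D-\beta L)$ is a klt log Fano pair. Then $\mathcal D_\beta$ is finite on potentials of finite energy. It attains its infimum if it has a minimizing sequence along which $\sup(\varphi-\varphi_0)$ and $E(\varphi)$ are bounded. Up to a constant, a minimizer solves (2.2), is smooth on $T$, and has $\varphi-\varphi_0$ bounded. For $\tau=1$, every Kähler–Einstein potential is a minimizer [BBEGZ19, Sections 2–4 and Appendix B]. For $\tau<1$ only the exponent of $e^{-\beta(\varphi-\varphi_0)}$ changes, which does not affect the first three assertions.
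- **(P3)** For a continuous metric $\chi$ on $L$, set
$$r_k(\chi)=\frac{\log\operatorname{vol}\{f\in R_k:|f|^2\le e^{k\chi}\}}{k\dim R_k}.$$
Then $r_k(\chi)-r_k(\varphi_0)$ tends to the energy of the largest element of $\mathcal P$ below $\chi$ [BB10, Theorem A]. We compute volumes in the coordinates given by the theta basis.

## 3 The tropical Kähler–Einstein problem

Let $N_*=N_0$ if $\tau=1$, and $N_*=0$ otherwise. By admissibility, $\tau b+(1-\tau)h$ is $N_*$-invariant and at least $C^{-1}\operatorname{dist}(\cdot,N_*)$.

### 3.1 Minimizers

For functions $u$ on $N_{\mathbb R}$ and $g$ on $S$, define
$$u^c(m)=\sup_x\big(c(x,m)-u(x)\big),\qquad g^c(x)=\sup_{m\in S}\big(c(x,m)-g(m)\big).$$
Both are convex and lower semicontinuous. Let $\mathcal U$ be the set of convex functions $u$ with $u-h$ bounded above and $\int e^{-\bar u}<\infty$. All of them are $C_0$-Lipschitz. The functional
$$\mathcal D(u)=\operatorname{av}u^c-\frac1\tau\log\int e^{-\bar u}\,dx$$
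is unchanged by adding constants and by translations in $N_*$.

**Lemma 3.1.** *On any set where $\mathcal D$ is bounded above we have, after adding constants and translating by $N_*$,*
$$|u(0)|\le C,\qquad \bar u(x)\ge |x|/C-C.\tag{3.1}$$
*The functional $\mathcal D$ attains its infimum. A minimizing sequence satisfying (3.1) has a subsequence converging locally uniformly to a minimizer.*

*Proof.* We may assume that $\bar u$ has minimum $0$, attained at a point $x_0\perp N_*$. Put $g=u^c$ and $A=\operatorname{av}g$. We have
$$g\ge c(x_0,\cdot)+\tfrac{1-\tau}\tau h(x_0).$$
Averaging gives $|x_0|\le CA$, and then $\operatorname{av}|g|\le CA$. By convexity, $|g|\le CA$ on a fixed ball about $0$ inside $S$. So (2.1) gives $\bar u\ge|x|/C-CA$. Together with $\bar u\ge0$, this yields $\bar u\ge |x|/(C(1+A))-C$. Hence
$$\mathcal D(u)\ge A-\tfrac n\tau\log(1+A)-C .$$
A bound on $\mathcal D$ therefore bounds $A$, which proves (3.1). The remaining assertions follow from the Arzelà–Ascoli theorem, Fatou's lemma for $u^c$, and dominated convergence. ∎

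For the rest of this section, $u$ is a minimizer with $\int e^{-\bar u}=1$, and $g=u^c$. Since $g^c\le u$ and $(g^c)^c=g$, minimality gives $u=g^c$. Put
$$\ell(x,m)=u(x)+g(m)-c(x,m)\ge0,\qquad \partial^cu(x)=\{m\in S:\ell(x,m)=0\}.$$

**Lemma 3.2.** *For every compact $X\subset N_{\mathbb R}$,*
$$\operatorname{vol}\partial^cu(X)\ge\operatorname{vol}(S)\int_Xe^{-\bar u}.\tag{3.2}$$
*The function $g$ is continuous on $S$.*

*Proof.* Let $f\ge0$ be continuous on $S$, and let $u_t=(g+tf)^c$ for $t>0$. Then $u_t^c\le g+tf$. As $t\to0$, the quotient $(u-u_t)(x)/t$ converges boundedly to $\min_{\partial^cu(x)}f$. So the inequality $\mathcal D(u_t)\ge\mathcal D(u)$ gives
$$\operatorname{av}f\ge\int\Big(\min_{\partial^cu(x)}f\Big)e^{-\bar u}dx .$$
Letting $f$ decrease to the indicator function of the compact set $\partial^cu(X)$ proves (3.2).

If $g$ is differentiable at $m\in\partial^cu(x)$, then $|\nabla g(m)|\le C|x|$ by (2.1). By (3.1) and (3.2), the set $\{|\nabla g|>t\}$ has exponentially small volume. Morrey's inequality shows that $g$ is uniformly continuous on the interior of $S$. Being convex and lower semicontinuous, $g$ is then continuous on $S$. ∎

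### 3.2 Newton polytopes near a minimizer

For rational $m$, let $\Pi_x(m)$ be the face of $\Pi(m)$ on which $\langle x,\cdot\rangle$ is maximal. If $m\in S$ and $p\in\Pi_x(m)$, then
$$u(y)\ge u(x)+\langle y-x,p\rangle-\ell(x,m)\quad\text{for all }y.\tag{3.3}$$
Call $x$ *generic* if $\langle x,\cdot\rangle$ is injective on $M$. In that case $\Pi_x(m)$ is a vertex, which we denote by $\nu_x(m)$.

**Lemma 3.3.** *Let $x$ be generic.*

1. *The map $\nu_x$ is injective. If $W\subset S$ is relatively open and $\nu_x(W\cap M_{\mathbb Q})$ lies in a compact set $K$, then $\operatorname{vol}W\le\operatorname{vol}K$.*
2. *If $\nu_x(m)=\sum s_i\nu_x(m_i)$ with $s_i\in\mathbb Q_{\ge0}$, then $\Pi(m)\subset\sum s_i\Pi(m_i)$.*

*Proof.* If two theta functions had the same maximal vertex, a linear combination of them would cancel it, contrary to (T2). So $\nu_x$ is injective. It maps $\frac1kM$ into itself, and counting lattice points proves (1).

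For (2), choose $k$ and $l$ clearing the denominators of $m,m_i$ and of the $s_i$ respectively. The product $\prod\vartheta_{km_i}^{\,ls_i}$ has Newton polytope $kl\sum s_i\Pi(m_i)$, with maximal vertex $kl\,\nu_x(m)$. By (T2) and injectivity, $\vartheta_{klm}$ occurs in its expansion. A second application of (T2) gives the inclusion. ∎

Let $\Delta_x$ be the closed convex hull of $\nu_x(S\cap M_{\mathbb Q})$. This is an Okounkov body of $L$, and it has nonempty interior by Lemma 3.3(1).

**Proposition 3.4.** *At almost every $x_0$, the Hessian of $u$ is positive definite and $\nabla u(x_0)$ lies in the interior of $\Delta_{x_0}$.*

*Proof.* Let $\kappa$ be the sum, over all rational linear hyperplanes in $N_{\mathbb R}$, of $(n-1)$-dimensional measure weighted by $\operatorname{diam}\partial u$. At almost every point of a hyperplane, this diameter is the jump of the normal derivative of $u$. So $\kappa$ is bounded by the distributional Laplacian of $u$, and in particular it is locally finite. It is also singular with respect to Lebesgue measure.

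By Lebesgue differentiation and Alexandrov's theorem, almost every $x_0$ is generic and satisfies
$$\kappa(B(x_0,r))=o(r^n),\qquad \partial u(x_0+y)\subset p_0+Qy+o(|y|),$$
where $p_0=\nabla u(x_0)$ and $Q\ge0$ is the Hessian. Fix such a point, and write $\nu=\nu_{x_0}$ and $\Delta=\Delta_{x_0}$. Taking rational $m$ with $\ell(x_0,m)\to0$ in (3.3) shows that $p_0\in\Delta$.

**Step 1: a volume bound.** For compact $X\subset B(x_0,r)$, let $W(X)$ be the set of $m\in S$ with $\ell(x,m)<r^4$ for some $x\in X$. It is relatively open, and by (3.2)
$$\operatorname{vol}W(X)\ge C^{-1}\operatorname{vol}X.\tag{3.4}$$
Let $m\in W(X)$ be rational, with corresponding point $x$. By (3.3) and the Brøndsted–Rockafellar lemma, each point of $\Pi_x(m)$ is within $r^2$ of a subgradient of $u$ at a point within $r^2$ of $x$. Hence
$$\Pi_x(m)\subset p_0+Q(x-x_0)+o(r).\tag{3.5}$$
It follows that $\ell(x_0,m)\le Cr^2$. Now (3.3) at $x_0$ gives
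$$\langle y,\nu(m)-p_0\rangle\le Cr^2+\tfrac12\langle y,Qy\rangle+o(|y|^2).$$
Thus $|\nu(m)-p_0|\le C_1r$ for a constant $C_1$. If $Q$ had a kernel, one coordinate of $\nu(m)-p_0$ would be $o(r)$. Lemma 3.3(1) would then contradict (3.4) for the closed ball of radius $r$. So $Q>0$.

Suppose now that $p_0\in\partial\Delta$. The closed cone $\mathcal C$ spanned by $\Delta-p_0$ is then not all of $M_{\mathbb R}$. Fix a closed ball $H$ inside the unit ball with $-QH\subset\operatorname{int}\mathcal C$. Then $QH$ has positive distance from $\mathcal C$. Let $\varepsilon>0$ be smaller than this distance.

Choose rational $m_1,\dots,m_s\in S$ such that the cone $\mathcal C'$ spanned by the $\nu(m_i)-p_0$ contains $-QH$, and such that $\mathcal C\setminus\mathcal C'$ meets the unit ball in volume at most $\varepsilon$. Put
$$K_r=\{p_0+q: |q|\le C_1r,\ B(q,\varepsilon r)\subset\mathcal C'\}.$$
Take $r$ so small that $\Pi_x(m_i)=\{\nu(m_i)\}$ for all $i$ and all $x\in B(x_0,r)$.

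**Step 2: most segments cross few kinks of $u$.** For $y\in H$, let $J(y)$ be the sum of $\operatorname{diam}\partial u$ over the points of $[x_0,x_0+ry]$ that lie on rational hyperplanes. Radial projection from $x_0$ gives
$$\int_HJ(y)\,dy\le C\int_{B(x_0,r)}|x-x_0|^{1-n}d\kappa(x)=o(r).$$
So for small $r$ there is a compact set $H'\subset H$, of at least half the volume of $H$, on which $J\le\varepsilon r/4$. Put $X=x_0+rH'$.

**Step 3: no rational $m\in W(X)$ has $\nu(m)\in K_r$.** Suppose that one does. Let $x_0+ry$ be the corresponding point of $X$, and write $x_t=x_0+ty$. The face $\Pi_{x_t}(m)$ is a vertex except at finitely many times $t\in(0,r]$, and at those times $x_t$ lies on a rational hyperplane. We prove by induction over these times that
$$\operatorname{diam}\Pi_{x_t}(m)\le\operatorname{diam}\partial u(x_t).\tag{3.6}$$

Let $q$ be the maximal vertex just before time $t$. By the inductive hypothesis, $|q-\nu(m)|\le J(y)\le\varepsilon r/4$. Given $\delta>0$, use (3.3) to choose a rational $m'\in S$ such that $\Pi_{x_t}(m')$ is within $\delta$ of $\partial u(x_t)$. Choose $t'<t$ close to $t$ with $x_{t'}$ generic. Then $q=\nu_{x_{t'}}(m)$, and $p=\nu_{x_{t'}}(m')$ lies in $\Pi_{x_t}(m')$.

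For small $r$ and $\delta$ we have $|p-p_0-tQy|\le\varepsilon r/4$. Since $-Qy\in\mathcal C'$, it follows that $B(q-p,\varepsilon r/2)\subset\mathcal C'$. Every point of this ball has the form $\sum s_i(\nu(m_i)-p_0)$ with $s_i\ge0$ and $\sum s_i=O(r)$. Replacing $p_0$ by $p$ moves these points by $O(r^2)$. By convexity, for small $r$ the center $q-p$ therefore has the form $\sum s_i(\nu(m_i)-p)$ with $s_i\ge0$ and $\sum s_i\le1$.

Thus $q$ is a convex combination of $p$ and the $\nu(m_i)$, and the weights can be taken rational. Lemma 3.3(2) at $x_{t'}$ gives
$$\Pi(m)\subset s_0\Pi(m')+\sum_i s_i\Pi(m_i),\qquad s_0\le1 .$$
The point $q$ lies on the $x_t$-maximal face of both sides. On the right, this face is a translate of $s_0\Pi_{x_t}(m')$. Letting $\delta\to0$ proves (3.6).

Summing (3.6), we see that $\Pi_{x_r}(m)$ is within $\varepsilon r/4$ of $\nu(m)\in p_0+\mathcal C$. By (3.5) it is also within $o(r)$ of $p_0+rQy$. This contradicts the choice of $\varepsilon$, and completes Step 3.

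Consequently $\nu$ maps the rational points of $W(X)$ into $\big(p_0+\mathcal C\cap B(0,C_1r)\big)\setminus K_r$. The closure of this set has volume at most $C\varepsilon r^n$, with $C$ independent of $\varepsilon$. For small $\varepsilon$, this contradicts (3.4) and Lemma 3.3(1). ∎

**Corollary 3.5.** *Almost every point has an open neighborhood $O$ with the following property. There are $\eta>0$, a relatively open set $W\subset S$ containing every $m$ with $\ell(x,m)\le\eta$ for some $x\in O$, and an injective piecewise linear map $\nu:W\to M_{\mathbb R}$ with integral linear pieces, such that*
$$c(x,m)=\langle x,\nu(m)\rangle\quad\text{on }O\times W.$$

*Proof.* Let $x_0$ be as in Proposition 3.4. Then $\nabla u(x_0)$ is interior to the convex hull of finitely many points $\nu_{x_0}(m_i)$. Choose $O$ so that each $c(\cdot,m_i)$ is linear on it.

Let $W=\{m\in S:\ell(x_0,m)<2\eta\}$. For small $\eta$, (3.3) places $\nu_{x_0}(m)$ in this convex hull for every rational $m\in W$. By Lemma 3.3(2), for $x\in O$,
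$$c(x,m)\le\sum s_ic(x,m_i)=\langle x,\nu_{x_0}(m)\rangle\le c(x,m).$$

Evaluate this identity at $n$ independent rational points of $O$. By (T3), $\nu_{x_0}$ agrees on $W$ with a rational piecewise linear map $\nu$. It preserves each lattice $\frac1kM$, so its pieces are integral. It is injective on rational points, and hence injective. Finally, $\ell$ is uniformly Lipschitz in $x$, so the condition on $W$ holds after shrinking $O$. ∎

We write $G$ for the union of these neighborhoods. It is open and has full measure.

## 4 Constructing convex functions from metrics

Put $\pi_\beta=\beta\operatorname{Log}$. For a function $\varphi$ on $T$, define
$$\hat\varphi(x)=\sup_{\operatorname{Log}^{-1}(x)}\varphi,\qquad u_\varphi(x)=\beta\hat\varphi(x/\beta),\qquad \Gamma_\varphi=\hat\varphi\circ\operatorname{Log}-\varphi\ge0 .$$
Then $\beta\varphi=u_\varphi\circ\pi_\beta-\beta\Gamma_\varphi$. Cauchy's inequalities give $h\le\hat\varphi_0\le h+C$. For $\varphi\in\mathcal P$, the function $\hat\varphi$ is convex and $\hat\varphi-h$ is bounded above, so $\hat\varphi$ is $C_0$-Lipschitz.

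**Lemma 4.1.** *There is $\alpha>0$ such that, for all $\varphi\in\mathcal P$, all $\beta\le1$ and all $2C_0$-Lipschitz functions $f$ on $N_{\mathbb R}$,*
$$\beta^n\int_Te^{\alpha\Gamma_\varphi}e^{-f\circ\pi_\beta}\mu\le C\int e^{-f}dx .$$

*Proof.* Consider the functions $z\mapsto\varphi(e^{x/2}z)-\hat\varphi(x)$, for $\varphi\in\mathcal P$ and $x\in N_{\mathbb R}$. On $\{|\operatorname{Log}z|<3\}$ they are plurisubharmonic and at most $3C_0$. Their supremum on the unit torus is $0$. They therefore form a relatively compact family in $L^1_{\rm loc}$.

By the uniform Skoda theorem [GZ17], there is $\alpha>0$ such that the integral of $e^{\alpha\Gamma_\varphi}$ over the preimage of any unit ball under $\operatorname{Log}$ is at most $C$. On such a preimage, $f\circ\pi_\beta$ has bounded oscillation. Summing over a covering by unit balls proves the lemma. ∎

In particular $\int e^{-\beta\varphi_0}\mu<\infty$ for small $\beta$, so (P2) applies. Moreover, Jensen's inequality gives, uniformly in $\varphi$,
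$$\beta^n\int e^{-\beta\bar\varphi}\mu=e^{O(\beta)}\int e^{-\bar u_\varphi}dx.\tag{4.1}$$

For a continuous function $g$ on $S$, define
$$\psi=\psi_{g,k,\beta}=\frac1k\log\sum_{m\in kS\cap M}|\vartheta_m|^2e^{-kg(m/k)/\beta}\in\mathcal P .$$
Directly from the definition,
$$\beta\psi\le g^c\circ\pi_\beta+C_k\beta,\qquad \beta|\psi-\varphi_0|\le\sup|g|+C_k\beta.\tag{4.2}$$

**Lemma 4.2.**

1. *For every $\varphi\in\mathcal P$ we have $\beta E(\varphi)\le-\operatorname{av}u_\varphi^c$.*
2. *For every continuous $g$ and every $\varepsilon>0$, there is $k$ such that $\beta E(\psi_{g,k,\beta})\ge-\operatorname{av}g-\varepsilon-C\beta$ for all $\beta$.*

*Proof.* We first bound volumes from above. Let $\chi$ be a continuous metric on $L$, and let $\gamma=u_\chi^c$, a bounded convex function on $S$. Put
$$w(p)=\sup_x\big(\langle x,p\rangle-ku_\chi(x)\big).$$
If $f=\sum a_pz^p$ satisfies $|f|^2\le e^{k\chi}$, Cauchy's inequalities give $|a_p|^2\le e^{-w(p)/\beta}$.

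The function $w$ is convex, and its maximum on $\operatorname{Newt}\vartheta_m$ is $k\gamma(m/k)$. By (T2), the maximum of $w$ on the exponents of $f=\sum f_m\vartheta_m$ is therefore $\max_{f_m\neq0}k\gamma(m/k)$.

Order the exponents by $w$, breaking ties arbitrarily. Let $p_1,\dots,p_d$, with $d=\dim R_k$, be the leading exponents of the nonzero elements of $R_k$. Counting dimensions shows that the numbers $w(p_i)$ are the numbers $k\gamma(m/k)$, $m\in kS\cap M$, with multiplicity. The map $(f_m)\mapsto(a_{p_i})$ is invertible and has an integer matrix by (T1). So it does not decrease volume, and we obtain
$$\limsup_k r_k(\chi)\le-\beta^{-1}\operatorname{av}u_\chi^c.\tag{4.3}$$
In particular $\limsup r_k(\varphi_0)\le C$.

Next we bound volumes from below. Subdivide $S$ into rational polytopes $\sigma$ on which $g$ oscillates by at most $\varepsilon$. Choose $k$ so that every $k\sigma$ is a normal lattice polytope. Each lattice point $m\in lk\sigma$ is a sum of $l$ lattice points $m_i\in k\sigma$. The product $F_m=\prod\vartheta_{m_i}$ satisfies
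$$|F_m|^2e^{-lk(g(m/lk)+\varepsilon)/\beta}\le e^{lk\psi}.$$
By (T1), the $F_m$ form a basis of $R_{lk}$ that is unitriangular with respect to the theta basis. The unit ball contains every combination of the rescaled $F_m$ with coefficients of modulus at most $1/\dim R_{lk}$. Hence
$$\liminf_l r_{lk}(\psi)\ge-\beta^{-1}(\operatorname{av}g+\varepsilon).\tag{4.4}$$
The case $g=0$, $k=k_0$ gives $\liminf r_k(\varphi_0)\ge0$.

Part (2) now follows from (P3) and (4.4). For part (1), choose continuous metrics $\chi_j$ decreasing to $\varphi$. Since $E$ is monotone, (P3) and (4.3) give $\beta E(\varphi)\le-\operatorname{av}u^c_{\chi_j}$. The functions $u_{\chi_j}^c$ increase to $u_\varphi^c$, so we conclude by monotone convergence. ∎

**Proposition 4.3.** *For small $\beta$, the functional $\mathcal D_\beta$ has a minimizer $\varphi_\beta$, which we normalize by (2.2). After translation by $N_*$, the functions $u_\beta=u_{\varphi_\beta}$ satisfy (3.1) uniformly. Every sequence $\beta\to0$ has a subsequence along which $u_\beta$ converges locally uniformly to a minimizer $u$ of $\mathcal D$ with $\int e^{-\bar u}=1$.*

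*Proof.* By (4.1) and Lemma 4.2(1), every $\varphi$ of finite energy satisfies
$$\mathcal D_\beta(\varphi)\ge\mathcal D(u_\varphi)-C\beta.\tag{4.5}$$
The group $\exp N_*$ acts on $(Y,L)$ and preserves $\mu$. It changes $\mathcal D_\beta$ by an additive character. This character vanishes because $\mathcal D_\beta$ is bounded below.

By Lemma 3.1 we may therefore assume that (3.1) holds along a minimizing sequence. Then $\sup(\varphi-\varphi_0)$ is bounded, by (P1) for the unit torus, and $E(\varphi)$ is bounded by (4.1). So a minimizer exists by (P2).

Let $g$ be the transform of a minimizer of $\mathcal D$. It is continuous by Lemma 3.2. Testing $\mathcal D_\beta$ on $\psi_{g,k,\beta}$ and using (4.2) and Lemma 4.2(2), we get $\limsup_{\beta\to0}\min\mathcal D_\beta\le\min\mathcal D$. By (4.5), $\mathcal D(u_\beta)\to\min\mathcal D$. By (2.2) and (4.1), $\int e^{-\bar u_\beta}\to1$. Lemma 3.1 finishes the proof. ∎

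## 5 Constructing special Lagrangian tori

In this section $\beta\to0$ along a sequence for which $u_\beta\to u$, and $g=u^c$. We write $\rho_\beta=\operatorname{MA}(\varphi_\beta)$, a probability measure.

### 5.1 Uniform convergence

**Lemma 5.1.** *Fix $k$ and $\varepsilon>0$, and let $\psi=\psi_{g,k,\beta}$. For small $\beta$, the function $F=\beta(\psi-\varphi_\beta)$ is at most $2\varepsilon$ on $T$.*

*Proof.* We run Kołodziej's argument [Koł98, EGZ09] with constants independent of $\beta$. By (2.2),
$$\rho_\beta\le e^{\beta(\Gamma_{\varphi_\beta}+\Gamma_{\varphi_0})}\,e^{-\bar u_\beta\circ\pi_\beta}\,\beta^n\mu.\tag{5.1}$$
By (4.2), $F\le(u-u_\beta)\circ\pi_\beta+\beta\Gamma_{\varphi_\beta}+C_k\beta$. So (3.1) and Lemma 4.1 give $\rho_\beta\{F>\varepsilon\}\to0$.

Let $\chi\in\mathcal P$ satisfy $\sup(\chi-\psi)=0$. By (4.2) and (P1), $u_\chi(0)\ge-C$. Hence $\beta(\psi-\chi)\le C(1+|\pi_\beta|)+\beta\Gamma_\chi$. By (5.1), (3.1), Lemma 4.1 and Hölder's inequality, there is $a>0$, independent of $\beta$ and $\chi$, with
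$$\int e^{a\beta(\psi-\chi)}\rho_\beta\le C.\tag{5.2}$$

Define
$$\operatorname{cap}K=\sup\Big\{\int_K\operatorname{MA}(\chi):\chi\in\mathcal P,\ \psi-\beta^{-1}\le\chi\le\psi\Big\}.$$
For a non-pluripolar compact set $K$, let $\chi_K$ be the regularized supremum of all $\chi\in\mathcal P$ with $\chi\le\psi$ on $K$. Then $\chi_K\ge\psi$, with equality almost everywhere on $K$, and $\operatorname{MA}(\chi_K)$ is carried by $K$.

Put $\lambda=\max(1,\beta\sup(\chi_K-\psi))$. The competitor $\psi+(\chi_K-\psi)/\lambda-1/\beta$ shows that $\operatorname{cap}K\ge\lambda^{-n}$. On the other hand, (5.2) gives $\rho_\beta(K)\le Ce^{-a\lambda}$. Thus $\rho_\beta\le C\operatorname{cap}^2$.

For a competitor $\chi$ and $0<t\le1$, put $\chi_t=(1-t)\psi+t\chi-s/\beta$. Then
$$\{F>s+t\}\subset\{\varphi_\beta<\chi_t\}\subset\{F>s\}.$$
The comparison principle gives $t^n\operatorname{cap}\{F>s+t\}\le\rho_\beta\{F>s\}$. So $f(s)=\rho_\beta\{F>s\}$ satisfies
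$$f(s+t)\le Ct^{-2n}f(s)^2 .$$
Iterate this from $s=\varepsilon$ with steps $\varepsilon2^{-j}$, $j\ge1$. It gives $f(2\varepsilon)=0$ once $f(\varepsilon)$ is small enough. Since $F$ is continuous on $T$, the lemma follows. ∎

**Proposition 5.2.** *The difference $\beta\varphi_\beta-u\circ\pi_\beta$ tends to $0$ uniformly over compact subsets of $G$.*

*Proof.* The upper bound follows from $\beta\varphi_\beta\le u_\beta\circ\pi_\beta$.

For the lower bound, let $X$ be a compact subset of a neighborhood $O$ as in Corollary 3.5, and let $\varepsilon<\eta$. Since $g$ is continuous, there is $k$ such that every $x\in X$ has some $m\in S\cap\frac1kM$ with $\ell(x,m)\le\varepsilon$. For each of these finitely many $m$, the function $c(\cdot,m)$ is linear on $O$. So one monomial of $\vartheta_{km}$ strictly dominates all the others over $X$.

For small $\beta$ and $\pi_\beta(z)=x$, we get $|\vartheta_{km}(z)|^2\ge\frac12e^{kc(x,m)/\beta}$. Hence $\beta\psi_{g,k,\beta}\ge u\circ\pi_\beta-2\varepsilon$ over $X$. Now apply Lemma 5.1. ∎

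### 5.2 Smooth convergence and the fibration

On the universal cover of $T$, put $\zeta=\beta\log z$, so that $\pi_\beta=\zeta+\bar\zeta$. Let $v_\beta(\zeta)=\beta\varphi_\beta(z)$ and $v^0_\beta(\zeta)=\beta\varphi_0(z)$. Then $\omega_\beta=dd^cv_\beta$, and (2.2) reads
$$\det\Big(\frac{\partial^2v_\beta}{\partial\zeta_j\partial\bar\zeta_k}\Big)=\operatorname{vol}(S)\,e^{-\tau v_\beta-(1-\tau)v_\beta^0}.\tag{5.3}$$

**Proposition 5.3.** *There is an open set $B\subset G$ of full measure on which $u$ is smooth and $\det D^2u=\operatorname{vol}(S)e^{-\bar u}$. Over $B$, we have $v_\beta\to u(\zeta+\bar\zeta)$ in $C^\infty_{\rm loc}$.*

*Proof.* Remove from $G$ the finitely many hyperplanes on which two exponents occurring in $\varphi_0$ have the same value. Over the remaining set, $v_\beta^0\to h(\zeta+\bar\zeta)$ smoothly, and $h$ is locally linear.

The complex Monge–Ampère operator is continuous under uniform limits. So by Proposition 5.2 and (5.3), $u$ solves the stated equation there in the sense of Alexandrov. At almost every point the Hessian of $u$ is positive definite, so the small sections of $u$ at that point are compact. By Caffarelli's regularity theory [Caf90] and Schauder estimates, $u$ is smooth near such a point. This defines $B$.

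Savin's theorem [Sav07] says that a viscosity solution of a smooth elliptic equation, which is sufficiently $C^0$-close to a smooth solution along which the equation is uniformly elliptic, satisfies uniform interior $C^{2,\gamma}$ bounds. On a small ball, the implicit function theorem for the Dirichlet problem gives smooth solutions of (5.3) that converge smoothly to $u(\zeta+\bar\zeta)$. We compare $v_\beta$ with these, using Proposition 5.2. Interpolation and Schauder estimates then give convergence of all derivatives. ∎

**Proposition 5.4.** *Let $X\Subset B$ be open. For small $\beta$ there are disjoint special Lagrangian tori $\Lambda_x\subset T$, for $x\in X$, which are the fibers of a smooth fibration of an open set. The $\rho_\beta$-measure of this set tends to at least $\int_Xe^{-\bar u}$. The periods of $d^c\varphi_\beta$ on $H_1(\Lambda_x,\mathbb Z)=N$ converge to $\nabla u(x)$.*

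*Proof.* We follow [Zha17]. For $x$ near $\overline X$, translate the region $\{|\operatorname{Log}z-x/\beta|<1\}$ to $\{|\operatorname{Log}z|<1\}$. Translation preserves $\Omega$. By Proposition 5.3, the translates of $\beta^{-2}\omega_\beta$ converge smoothly, uniformly in $x$, to the flat form
$$\frac i{2\pi}\sum u_{jk}(x)\,d\log z_j\wedge d\log\bar z_k .$$

Consider graphs $\operatorname{Log}z=\sigma(\arg z)$, with $\sigma\in C^{2,\gamma}$ of mean zero. On such a graph both $\omega_\beta$ and $\operatorname{Im}(i^{-n}\Omega)$ are exact. For the flat form, the linearization of this pair of restrictions at $\sigma=0$ is, up to constants, the operator $(d,d*)$ applied to $\sum u_{jk}(x)\sigma_k\,d\arg z_j$. By Hodge theory it is an isomorphism onto pairs of exact forms.

The implicit function theorem gives a unique small solution $\sigma_x$, and it is smooth. Both $\sigma_x$ and its derivative with respect to $x/\beta$ tend to $0$ in $C^{2,\gamma}$. So the graphs are disjoint and fiber an open set. For small $\beta$, this set contains the $\pi_\beta$-preimage of any given compact subset of $X$. The last two assertions follow from (2.2) and Proposition 5.3. ∎

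## 6 The main result

**Theorem 6.1.** *Let $V$, $S$ and $\tau$ be as in Theorem 1.2. Up to translation by $N_*$, the functional $\mathcal D$ has a unique minimizer $u$ with $\int e^{-\bar u}=1$. There is an open set $B\subset N_{\mathbb R}$ of full measure with the following properties.*

1. *On $B$, the function $u$ is smooth and $\det D^2u=\operatorname{vol}(S)e^{-\bar u}$. For small rational $\beta$, minimizers $\varphi_\beta$ of $\mathcal D_\beta$ exist. Normalized by (2.2) and suitably translated by $\exp N_*$, they satisfy*
$$\beta\varphi_\beta(e^{\zeta/\beta})\longrightarrow u(\zeta+\bar\zeta)\quad\text{in }C^\infty_{\rm loc}\text{ over }B .$$
2. *For every $\varepsilon>0$ and all sufficiently small $\beta$, an open subset of $Y$ carrying at least the fraction $1-\varepsilon$ of the volume of $\omega_\beta$ is smoothly fibered by special Lagrangian tori over an open subset of $B$. The action coordinates for $\beta^{-1}\omega_\beta\in c_1(L)$ converge to $\nabla u$.*
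3. *For $x\in B$, the set $\partial^cu(x)$ is a single point $\mathbf m(x)$. The map $\mathbf m:B\to S$ is an open embedding whose image has full measure. Locally $\nabla u=\nu\circ\mathbf m$, where $\nu$ is piecewise linear with pieces in $\operatorname{GL}(M)$.*

*Proof.* First let $u$ be a subsequential limit as in Proposition 4.3, and let $B$ be given by Proposition 5.3. We prove (3) for this $u$.

Let $x\in B$, and take $O,W,\nu$ as in Corollary 3.5. Every $m\in\partial^cu(x)$ satisfies $\nu(m)=\nabla u(x)$. Since $\nu$ is injective, $\mathbf m(x)$ is well defined. The map $\mathbf m$ has closed graph, so it is continuous. Since $\nabla u$ is a local diffeomorphism, $\mathbf m$ is locally injective, and hence open.

For a small closed ball $X\subset B$, the equation for $u$, the integrality of $\nu$ and (3.2) give
$$\operatorname{vol}(S)\int_Xe^{-\bar u}=\operatorname{vol}\nabla u(X)=\int_{\mathbf m(X)}|\det D\nu|\ \ge\ \operatorname{vol}\mathbf m(X)\ \ge\ \operatorname{vol}(S)\int_Xe^{-\bar u}.$$
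So $|\det D\nu|=1$, and $\mathbf m$ locally carries $\operatorname{vol}(S)e^{-\bar u}dx$ to Lebesgue measure. By (3.2), $\mathbf m(B)$ has full measure in $S$. If $\mathbf m$ were not injective, it would cover an open set twice, and its image would have volume less than $\operatorname{vol}(S)$. This proves (3).

Next we prove uniqueness. Put $u_1=u$, and let $u_0$ be any minimizer with $\int e^{-\bar u_0}=1$. Let $g_i=u_i^c$ and $u_{1/2}=(\frac12g_0+\frac12g_1)^c$. Convexity of $h$ and of $c(\cdot,m)$ gives
$$\bar u_{1/2}\big(\tfrac{x+y}2\big)\le\tfrac12\bar u_0(x)+\tfrac12\bar u_1(y).\tag{6.1}$$
The Prékopa–Leindler inequality gives $\int e^{-\bar u_{1/2}}\ge1$, and minimality forces equality. By Dubuc's description of the equality case [Dub77], there is $\xi$ such that
$$\bar u_0(x)=\bar u_{1/2}(x+\xi/2)=\bar u_1(x+\xi)\quad\text{for all }x.$$
Thus (6.1) is an equality whenever $y=x+\xi$. If $\tau<1$, taking $x=-\xi/2$ gives $h(\xi)+h(-\xi)=0$, so $\xi=0$.

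If $\tau=1$, the equality shows that $\partial^cu_0(x)$ meets $\partial^cu_1(x+\xi)$. By Corollary 3.5, $\partial^cu_0(x)$ is a single point $\mathbf m_0(x)$ for almost every $x$. So $\mathbf m^{-1}\circ\mathbf m_0$ is translation by $\xi$ almost everywhere.

The pairing $c$ and Lebesgue measure do not depend on the seed. The same argument therefore shows that $\mathbf m^{-1}\circ\mathbf m_0$ is a translation in each adjacent seed. The tropical mutation in direction $i$ is nonlinear exactly along $v_i^\perp$. It can conjugate translation by $\xi$ to a translation only if $\xi\in v_i^\perp$. Hence $\xi\in N_0$, which proves uniqueness.

Finally, translate $u$ and the $u_\beta$ so that the barycenters of $e^{-\bar u}$ and $e^{-\bar u_\beta}$ are orthogonal to $N_*$. By (3.1), these translations are bounded. All subsequential limits of $u_\beta$ now coincide. Part (1) follows from Propositions 4.3 and 5.3. Part (2) follows from Proposition 5.4, applied to a set $X$ with $\int_Xe^{-\bar u}>1-\varepsilon$. ∎

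**Remark 6.2.** The limit is determined by the polytope $S$ and the Newton polytopes of the theta functions. No finiteness property of the scattering diagram is used. In particular, the limiting metric is smooth on an open dense set even in regions where the walls are dense.

We end with examples to which the untwisted case applies.

**Example 6.3.** Suppose that $L=D$, that the Fano variety $Y$ is Kähler–Einstein, and that $N_0$ generates a maximal torus of $\operatorname{Aut}Y$. We claim that $S$ is balanced.

Let $v_x$ be the monomial valuation with $v_x(\vartheta_m)=-c(x,m)$. By Lemma 2.1, its log discrepancy on $Y$ is $v_x(D)$. By (T2), its expected vanishing order on $-K_Y$ is $v_x(D)-b(x)$. So $b(x)$ is the difference of the two, which is the Fujita–Li invariant of $v_x$. On a Kähler–Einstein Fano variety, this invariant vanishes on valuations induced by a maximal torus, and it is positive on all other quasi-monomial valuations invariant under that torus [Ber16, XZ20, LXZ22]. This proves the claim.

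One instance is the pentagon of [CMN22, Figure 1], which compactifies the $A_2$ cluster variety to the quintic del Pezzo surface. Another is any Grassmannian, with $D$ the union of the cyclically consecutive Plücker hyperplanes. The complement of $D$ is a cluster variety of full rank with a reddening sequence [Sco06, MS16], and the diagonal torus acts on it. By (T2) and (T3), the inequalities $\operatorname{ord}_{D_j}\vartheta_m\ge-1$ cut out the required polytope $S$.

So on every Grassmannian, the Kähler–Einstein metrics with small cone angle along the positroid divisor carry special Lagrangian torus fibrations on almost all of their volume. The bases of these fibrations exhaust $S$ up to a set of measure zero.
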